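\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\epsilon=\varepsilon
\let\phi=\varphi
\let\p\partial
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\fib}[2]{\langle #1\rangle^{\mathrm{fib}}_{#2}}
\newcommand{\sct}[2]{\langle #1\rangle^{\mathrm{sec}}_{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Orderability of prequantisation bundles}
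\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the prequantisation bundle of an arbitrary closed integral
symplectic manifold is orderable unless the symplectic class is invertible
in quantum cohomology and its negative powers satisfy a growth condition.
In particular, the bundle is orderable if its base is not uniruled.
This result is applied to polarised projective manifolds and gives a complete
answer for polarised surfaces of degree at least two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Positive loops and quantum cohomology}
Let $(Y,\ker\alpha)$ be a closed connected co-oriented contact manifold.
A loop of contactomorphisms is positive if its contact Hamiltonian is
everywhere positive. We call $Y$ {\it orderable\/} if no positive loop is
contractible in $\Cont(Y)$. By \cite[Criterion~1.2.C]{ElPo}, this happens exactly when
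non-negative isotopies define a partial order on the universal cover
of $\Cont(Y)$. (In the language of~\cite{ChNe}, the group is then universally orderable.)

Eliashberg and Polterovich~\cite{ElPo} studied this property for two
classical families of contact manifolds. For the first one, the spherical cotangent bundles,
the problem is solved: they are all orderable, see Eliashberg, Kim, and
Polterovich~\cite{ElKiPo} and Chernov and Nemirovski~\cite{ChNe}.
This paper is about the second family.
Let $(B,\omega)$ be a closed connected symplectic manifold of dimension $2m>0$.
A {\it prequantisation bundle\/} over it is a principal $\R/\Z$-bundle
$P\to B$ with a connection form $\alpha$ such that $d\alpha$ is the pull-back
of~$\omega$. It exists if the class $e:=[\omega]$ is integral, and $\alpha$ is
a contact form on it.

Here the answer depends on the base. The sphere $S^{2m+1}\to\CP^m$ is not
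orderable~\cite{ElKiPo}, and further non-orderable examples were found by
Hedicke and Shelukhin~\cite{HeSh}. Orderability is known for real projective
spaces \cite{Gi,ElPo}, lens spaces~\cite{Sa}, certain toric bases~\cite{BoZa},
and symplectically aspherical bases \cite{AlFuMe}, see also~\cite{CaKiZh}.
The Floer theoretic work of Albers, Shelukhin, and Zapolsky~\cite{AlShZa},
Albers and Kang~\cite{AlKa}, and Bae, Kang, and Kim~\cite{BaKaKi} links
the problem to quantum multiplication by~$e$ under monotonicity
or similar assumptions on~$B$. We obtain a criterion that applies to every base.

Let $\Lambda$ be the Novikov ring of series $\sum c_Aq^A$, where $A\in H_2(B;\Z)$, $c_A\in\Q$,
and for each $t\in\R$ only finitely many non-zero terms have $\omega(A)\le t$.
The quantum product on $QH(B)=H^*(B;\Q)\otimes\Lambda$ is written as
$$
a*b=\sum_A(a*b)_A\,q^A,\qquad \int_B(a*b)_A\,c=\langle a,b,c\rangle_A,
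$$
where the brackets denote the genus zero Gromov--Witten invariants of~$B$, see~\cite{FuOn}.
For a non-zero element of $QH(B)$, let $\val(\sum a_Aq^A)$ be the
least value of $\omega(A)$ with $a_A\ne0$. Powers of $e$ are always taken in $QH(B)$.
The following result is a consequence of Theorem~\ref{Inverse}.

\begin{thm}
\label{main}
Suppose that a prequantisation bundle over $(B,\omega)$ is not orderable.
Then $e=[\omega]$ is invertible in $QH(B)$ and
\begin{equation}
\label{growth}
\val(e^{-l})+l\longrightarrow+\infty\quad\mbox{as } l\to+\infty.
\end{equation}
\end{thm}

In particular, after the substitution $q^A\mapsto T^{\omega(A)}$, every eigenvalue
of quantum multiplication by $e$ is non-zero and has $T$-adic valuation less than~$1$.
For the standard sphere, these eigenvalues are the roots of $\lambda^{m+1}=T$.
The invertibility assertion extends the obstruction suggested by the papers cited above
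to arbitrary $B$, with rational coefficients. Condition~\eqref{growth} is a second
obstruction, which does not follow from the first, see Example~\ref{Products}.

\subsection{Rational curves and orderability}
Theorem~\ref{main} can be used without computing any quantum products.
Write $c_1(A)$ for the value of $c_1(TB)$ on~$A$.

\begin{cor}
\label{Curves}
Suppose that a prequantisation bundle over $(B,\omega)$ is not orderable, and let
$J_B$ be any $\omega$-compatible almost complex structure.
\begin{itemize}
\item[1)] $B$ is symplectically uniruled, i.e.\ has a non-zero genus zero Gromov--Witten
invariant with a point constraint in a non-zero class. In particular,
every point of $B$ lies on a non-constant $J_B$-holomorphic sphere.
\item[2)] There is a genus zero $J_B$-holomorphic stable map whose class satisfies
$$
0<\omega(A)<c_1(A)\le m+1.
$$
\end{itemize}
\end{cor}

\begin{proof}
Since $e$ is invertible, $e*[\mathrm{pt}]\ne0$. The cup product of these classes vanishes,
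so $\langle e,[\mathrm{pt}],c\rangle_A\ne0$ for some $c$ and some $A\ne0$.
This proves~(1), cf.~\cite{Mc}.

Call a class $A$ active if the operator $(e*\,\cdot\,)_A$ is non-zero. This operator has
degree $2-2c_1(A)$, so an active class has $c_1(A)\le m+1$. It is also represented by a stable map.
If (2) fails, then $\omega(A)\ge c_1(A)$ for every active class.
In each non-zero term $a_Aq^A$ of $e^l$, the class $A$ is a sum of active
classes and $\deg a_A+2c_1(A)=2l$. Hence, $\val(e^l)\ge l-m$. Since
$0=\val(1)\ge\val(e^l)+\val(e^{-l})$, we get $\val(e^{-l})+l\le m$, contrary to~\eqref{growth}.
\end{proof}

An ample line bundle $L$ on a complex projective manifold $B$ determines a
prequantisation bundle $P(B,L)$ with $e=c_1(L)$, namely, the link of the vertex of the
affine cone over $(B,L)$. Taking the integrable $J_B$ in Corollary~\ref{Curves}, we get
the following.

\begin{cor}
\label{Projective}
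$P(B,L)$ is orderable if $B$ is not uniruled or if $K_B+L$ is nef.
\end{cor}

This covers every polarisation of every manifold of non-negative Kodaira dimension,
and also every Fano manifold with $L=-K_B$. On a surface, $K_B+L$
is nef with very few exceptions. Recall that a polarised surface $(B,L)$ is a {\it scroll\/}
if $B$ is a $\CP^1$-bundle over a curve and $L$ has degree one on the fibres.
The {\it quadric\/} is the scroll $(\CP^1\times\CP^1,\OO(1,1))$.

\begin{thm}
\label{Surfaces}
Let $(B,L)$ be a polarised projective surface with $L^2\ge2$. Then $P(B,L)$ is
non-orderable if and only if $(B,L)$ is a scroll different from the quadric.
\end{thm}

The proof is given in~\S\ref{Scrolls}; its `if' part is deduced from~\cite{HeSh}.
The case $L^2=1$ is settled there as well, with the exception of scrolls
over curves of positive genus, which remain undecided.

\begin{exm}
\label{Products}
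Let $B=\CP^1\times\CP^1$ and $L=\OO(d_1,d_2)$ with $d_1\le d_2$.
Then $e=d_1x_1+d_2x_2$, where $x_i*x_i=q_i$ and $\val(q_i)=d_i$, so
$$
e*(d_1x_1-d_2x_2)=d_1^2q_1-d_2^2q_2.
$$
If $d_1=d_2$, then $e$ becomes a zero divisor after setting $q_1=q_2$. Hence, it is
not invertible and $P(B,L)$ is orderable. For the quadric, this recovers the known
orderability of $ST^*S^3$. If $d_1<d_2$, then $e$ is invertible. Nevertheless,
$P(B,L)$ is orderable for $d_1\ge2$ because $K_B+L$ is nef. For $d_1=1<d_2$, it is not orderable
by Theorem~\ref{Surfaces}.
\end{exm}

The converse of Theorem~\ref{main} is false: its conclusion holds for
$(\CP^2,\OO(2))$, whose prequantisation $\RP^5$ is orderable.
Note also that, by the work of Fraser, Polterovich, and Rosen~\cite{FrPoRo},
the universal cover of $\Cont(P)$ carries an unbounded bi-invariant metric
whenever $P$ is orderable.

\subsection*{Acknowledgments}
The proof uses several ideas from elsewhere. Counting holomorphic sections
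of a fibration associated with a loop is due to Seidel~\cite{Se}; for open manifolds
and positive loops, see Ritter~\cite{Ri} and Cant, Hedicke, and Kilgore~\cite{CaHeKi}.
Encoding tangency to a divisor by an orbifold structure of large order
goes back to Cadman~\cite{Ca} and Abramovich, Cadman, and Wise~\cite{AbCaWi}.
Marked points of large and of intermediate age appear in the work of Fan, Wu, and
You~\cite{FaWuYo} and You~\cite{Yo}. The virtual technique on which we rely is the
genus zero orbifold Gromov--Witten theory of Chen and Ruan~\cite{ChRu}.

\section{A convex fibration over the sphere}

\subsection{Contact fibrations and positive loops}
The contractible positive loop enters the argument only through the following lemma.
For the general relation between curvature and contact structures on fibre bundles,
see Lerman~\cite{Le}.

\begin{lem}
\label{Fat}
If a closed contact manifold $(Y^{2m+1},\ker\alpha)$ has a contractible positive loop
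of contactomorphisms, then there is a contact form $\beta$ on $Y\times S^2$
whose restriction to each fibre $Y\times\{z\}$ is~$\alpha$.
\end{lem}

\begin{proof}
Let $f_t$, $t\in\R/\Z$, be the loop and $H_t>0$ its Hamiltonian. Define positive functions
$g_t$ by $f_t^*\alpha=(g_t\circ f_t)\,\alpha$. Choose $\epsilon>0$ with
$H_t>\epsilon(1+g_t)$ and a non-decreasing smooth function $\chi:[0,1]\to[0,1]$
equal to $0$ near $0$ and to $1$ near~$1$. The function
$$
G=(1-\chi(u))\,\epsilon u+\chi(u)\bigl(H_t-\epsilon(1-u)g_t\bigr)
$$
on $Y\times[0,1]\times\R/\Z$ satisfies $\p_uG>0$. Therefore $\beta_0=\alpha-G\,dt$ is
a contact form:
$$
\beta_0\wedge(d\beta_0)^{m+1}=-(m+1)\,\p_uG\;\alpha\wedge(d\alpha)^m\wedge du\wedge dt.
$$
Near $u=0$, we have $\beta_0=\alpha-\epsilon u\,dt$. Near $u=1$, the pull-back of $\beta_0$ by the map
$(y,u,t)\mapsto(f_t(y),u,t)$ is a positive multiple of $\alpha+\epsilon(1-u)\,dt$.
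Regard $\sqrt u$ and $\sqrt{1-u}$ as polar radii on two discs. Both model
forms extend as contact forms over the centres of these discs. We obtain a co-oriented contact
structure on the $Y$-bundle over $S^2$ with clutching loop $f_t$,
and it induces $\ker\alpha$ on every fibre.

The loop is contractible, so this bundle has a trivialisation by co-orientation preserving
contactomorphisms of the fibres. In this trivialisation, a contact form
restricts to a positive multiple of $\alpha$ on each fibre, and it remains to rescale it.
\end{proof}

From now until the end of~\S\ref{Inv}, $P\to B$ is a non-orderable prequantisation bundle
and $\beta=\alpha+K$ is a contact form on $P\times S^2$ given by the lemma.
The $1$-form $K$ vanishes on the fibres $P\times\{z\}$.

The form $d(r\beta)$ on $P\times(0,\infty)\times S^2$ is symplectic, and so is
its restriction to each fibre of the projection to~$S^2$. Hence, the orthogonal
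complements of the fibres are symplectic planes that project isomorphically to $TS^2$.
We orient $S^2$ so that $d(r\beta)$ is positive on these planes. Fix a complex structure
and an area form $\nu$ of total area one defining this orientation, and put $h=[\nu]$.

\subsection{Orbifold fillings}
\label{Fill}
Let $k$ be a prime, which will be chosen in~\S\ref{Total}. Denote the
circle action on $P$ by $\phi_\theta$ and consider the orbifold
$$
W=(P\times\CC)/(\R/\Z),\qquad \theta\cdot(y,w)=(\phi_{k\theta}(y),\exp(-2\pi i\theta)\,w).
$$
It is a bundle over $B$ with fibre $\CC/(\Z/k)$. Its singular locus is the zero
section $Z=\{w=0\}$. Put $r=1+\pi|w|^2/k$. The invariant $1$-form
$r\alpha+\frac12|w|^2d\arg w$ takes the constant value $k$ on the generator
of the action, so its differential descends to a form $\omega_W$ on~$W$.
The slice $w\in\R_{>0}$ identifies $(W-Z,\omega_W)$ with
$$
\bigl(P\times(1,\infty),\,d(r\alpha)\bigr).
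$$
Along $Z$, the form $\omega_W$ is the sum of $\omega$ and the area form of~$\CC$.
Thus, $\omega_W$ is symplectic and $[\omega_W]=e$ in $H^2(W;\R)=H^2(B;\R)$.

The coordinate $w$ is a section of an orbifold line bundle $N\to W$ that vanishes
transversally along~$Z$. The power $N^{\otimes k}$ is the pull-back of the negative line
bundle over $B$ associated with~$P$, so
\begin{equation}
\label{c1N}
c_1(N)=-e/k.
\end{equation}

Fix an $\omega$-compatible almost complex structure $J_B$ on~$B$. The connection gives
a splitting $TW=\ker\alpha\oplus T\CC$. Choose an $\omega_W$-compatible almost complex
structure $J_W$ that equals $J_B\oplus i$ on $\{r\le2\}$ and is invariant under
the dilations $r\mapsto tr$, $t\ge1$, on $\{r\ge3\}$. If $u$ is a holomorphic curve, then
$w\circ u$ is a holomorphic section of $u^*N$ near $u^{-1}(Z)$. So an irreducible curve not
contained in $Z$ has positive local intersection numbers with~$Z$.

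\begin{lem}
\label{InZ}
Every non-constant closed irreducible $J_W$-holomorphic curve lies in~$Z$.
\end{lem}

\begin{proof}
The class $e=[\omega_W]$ is positive on such a curve. By~\eqref{c1N}, the intersection
number of the curve with $Z$ is negative.
\end{proof}

\subsection{The total space}
\label{Total}
Put $X=W\times S^2$ and $D=Z\times S^2$. Let $\rho(r)$ be a smooth function equal to $0$
for $r\le2$ and to $r$ for $r\ge3$. For an integer $C\ge2$, set
$$
\Omega=\omega_W+d(\rho(r)K)+C\nu.
$$
This closed form restricts to $\omega_W$ on the fibres of $X\to S^2$. The orthogonal
complements of the fibres form a horizontal distribution that does not depend on~$C$.
On this distribution, $\Omega=(C+\varkappa)\nu$ for a function $\varkappa$ that vanishes
on $\{r\le2\}$ and is positive on $\{r\ge3\}$. The compact region $\{2\le r\le3\}$ and
the function $\varkappa$ on it {\it do not depend on\/}~$k$. So we may make our choices
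in the following order:
\begin{itemize}
\item[1)] fix $C$ such that $C+\varkappa>0$, which makes $\Omega$ symplectic;
\item[2)] fix a prime $k>2C$ and put $s=(k-1)/2$.
\end{itemize}
Note that
\begin{equation}
\label{Mid}
[\Omega]=e+Ch,\qquad C\le s,\qquad s+C<k.
\end{equation}

Let $J$ be the almost complex structure on $X$ that equals $J_W$ on the fibres and
is lifted from $S^2$ on the horizontal planes. It is compatible with $\Omega$,
it is a product on $\{r\le2\}$, and the projection $X\to S^2$ is holomorphic.

\begin{prop}
\label{Compact}
For every $E>0$, the non-constant connected closed nodal $J$-holomorphic curves
of area at most $E$ are all contained in one compact subset of~$X$.
\end{prop}

\begin{proof}
On $\{r\ge3\}$, we have $\Omega=d(r\beta)+C\nu$. The structure $J$ is invariant under
dilations there and is compatible with the {\it exact\/} form $d(r\beta)$.
By Stokes' theorem, a non-constant closed curve must meet $\{r<3\}$.
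If it also reaches a level $r=t\ge6$, then it crosses the shell $\{t/2\le r\le t\}$.
Rescale this shell to $\{3\le r\le 6\}$ and apply the monotonicity lemma at a point of the curve with $r=4$.
It follows that the $d(r\beta)$-area of the curve in the original shell is at least $ct$, where $c>0$
depends only on $\beta$ and~$J$. Since $\nu$ is non-negative on the curve, $t\le E/c$.
\end{proof}

\begin{rem}
The proposition fails for the product structure on $W\times S^2$ because the
constant sections escape to infinity. This is the only point at which
non-orderability is used.
\end{rem}

\section{Twisted holomorphic spheres}

\subsection{Orbifold Gromov--Witten invariants (after Chen and Ruan~\cite{ChRu})}
\label{GW}
All curves have genus zero and all cohomology is rational.
A {\it twisted stable map\/} to $X$ is a representable stable holomorphic map $u$ from a nodal
orbifold curve with orbifold points only at marked points and (balanced) nodes.
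Each marked point and each branch of a node has a {\it type\/} $j\in\{0,\dots,k-1\}$.
It is determined by the condition that local holomorphic sections of $u^*N$ have the form
$\zeta^{j/k}f(\zeta)$, where $\zeta$ is a coordinate on the underlying Riemann surface
and $f$ is holomorphic. The points of non-zero type are the orbifold points, and they are mapped to~$D$.
The types of the two branches of a node add up to $0$ modulo~$k$.

The degree of an orbifold line bundle is congruent modulo $\Z$ to the sum of its
local exponents. So if a connected union of components projects to a class $A\in H_2(B;\Z)$,
then~\eqref{c1N} gives
\begin{equation}
\label{Cong}
\omega(A)+\sum j_i\equiv0\pmod k,
\end{equation}
where the sum is over the marked points on this union and over its branches of the nodes joining
it to the rest of the curve.

A marked point of type $0$ is evaluated in $X$ and a marked point of type $j\ne0$
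in the $j$th twisted sector, which is a copy of~$D$. Each of these $k$ sectors has
cohomology $H^*(B)\otimes H^*(S^2)$. For $a\in H^*(B)$, we write $a_j$ for the corresponding
class on the $j$th sector, and $1_1^{\,l}$ for a list of $l$ copies of the class~$1_1$.
The Poincar\'e pairing between the sectors $j$ and $k-j$ is
$\frac1k\int_{B\times S^2}$. On the untwisted sector, it is the usual pairing between
ordinary and compactly supported cohomology.

Only two kinds of homology classes will occur: the {\it fibre classes\/} $A$ and the
{\it section classes\/} $A+[S^2]$, where $A\in H_2(B;\Z)$. Their areas are $\omega(A)$
and $\omega(A)+C$. The corresponding invariants are denoted by $\fib{\cdots}{A}$ and
$\sct{\cdots}{A}$. In particular,
\begin{equation}
\label{Empty}
\sct{\cdots}{A}=0\quad\mbox{if }\omega(A)\le-C.
\end{equation}
By Proposition~\ref{Compact} and Gromov compactness, all moduli spaces are compact, except
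those of constant maps with no orbifold points. For the latter, one insertion must have compact support,
and the only non-zero invariants are the triple intersection numbers.

We use the following properties of the invariants, see \cite[\S3]{ChRu} and~\cite{FuOn}.
\begin{itemize}
\item[1)] {\it Locality.} An invariant is an integral over a virtual cycle of even dimension.
This cycle can be taken arbitrarily close to the moduli space and equal to it near a given compact set
of regular curves. Hence, if the insertions are represented by forms whose
supports are met at the respective marked points only by regular curves, then the invariant is the
orbifold integral over these curves. If there are no such curves, it is zero.
\item[2)] {\it Divisor axiom.} Inserting the untwisted class $h$ multiplies an invariant by
the degree of the curves over~$S^2$. The exception is that $\fib{h,x,x'}{0}$ is
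the Poincar\'e pairing of $hx$ and~$x'$.
\item[3)] {\it WDVV equation.} Given classes $x_1,\dots,x_4$ and a list of further insertions,
form the sum
$$
\sum\langle x_1,x_2,\dots,\psi_\mu\rangle\langle\psi^\mu,x_3,x_4,\dots\rangle
$$
over Poincar\'e dual bases $\psi_\mu$, $\psi^\mu$ and over all ways to distribute a fixed
homology class and the further insertions between the two factors.
This sum is graded symmetric in $x_1,\dots,x_4$.
\end{itemize}
We apply (3) only to section classes. One factor then has a fibre class, and the compactly
supported basis is used in that factor.

\begin{rem}
The target in~\cite{ChRu} is closed. To reduce to that case, fix a bound on the area and let
$\{r\le R\}$ be the compact set given by Proposition~\ref{Compact}. Cut $\rho$ off to zero
between the levels $R+1$ and $R+2$, and compactify $W$ by the symplectic cut at the level $R+3$.
Adding a large multiple of $\nu$ makes the form symplectic again and does not affect $J$
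on $\{r\le R+1\}$. Our moduli spaces are then open and closed
subsets of the moduli spaces of a closed orbifold, and a non-constant nodal curve belongs to them if and only if
all its non-constant components do. The Kuranishi structures, and their compatibility with forgetting
points and with splitting at nodes, restrict to these subsets.
\end{rem}

A curve in a fibre class projects to a point of $S^2$. Representing $h$ by two forms with
disjoint supports, we see from property~(1) that
\begin{equation}
\label{hh}
\fib{hx,hx',\dots}{A}=0.
\end{equation}

\subsection{Spheres in the fibres}
The next lemma reduces the fibre invariants to the base. It combines two standard
comparisons, for root gerbes and for submanifolds, cf.~\cite{AnJiTs} and~\cite{Zi}.

\begin{lem}
\label{Compare}
Fix a fibre class $A$ and types $j_1,\dots,j_n$, $n\ge3$, satisfying~\eqref{Cong}. Assume that
$A\ne0$ or that some $j_i\ne0$. Then the moduli space of twisted stable maps
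to $X$ is homeomorphic to $\MM_{0,n}(B,A)\times S^2$, and its virtual class is
$$
\frac1k\,c_{\mathrm{top}}(\mathcal R)\cap\bigl([\MM_{0,n}(B,A)]^{\mathrm{vir}}\times[S^2]\bigr).
$$
Here $\mathcal R$ is the orbifold vector bundle with fibres $H^1(u^*N)$. Its rank is
$$
\frac1k\Bigl(\omega(A)+\sum j_i\Bigr)-1.
$$
\end{lem}

\begin{proof}
By Lemma~\ref{InZ} and the assumption, each map $u$ in the moduli space has image in $Z\times\{z\}$
for some $z\in S^2$. A twisted stable map to $Z$ consists of a stable map $v$ to $B$, an orbifold
structure on its domain, and a $k$th root of $v^*N^{\otimes k}$. The domain is a tree of spheres,
so the types at the nodes are determined by~\eqref{Cong}, and the root
exists and is unique up to isomorphism. This gives the homeomorphism.

The bundle $u^*N$ has negative degree on each non-constant component and degree zero on each
constant one. A holomorphic section therefore vanishes on the non-constant components. On a connected
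union of constant components, it vanishes either everywhere or nowhere. Each maximal such union
meets a non-constant component or contains an orbifold point, and the section vanishes there.
Thus, $H^0(u^*N)=0$, and the rank of $\mathcal R$ is given by the orbifold Riemann--Roch formula.

It remains to compare the Kuranishi charts. The linearised Cauchy--Riemann operator at $u$
is block triangular. Its part tangent to $D$ is the linearised operator of $(v,z)$, and its normal part is the
$\bar\p$-operator of $u^*N$. Pull back an obstruction space for $v$. The solutions of the
thickened equation in $D$ are exactly the lifts of the solutions in $B\times S^2$.
So the chart for $D$ differs from the chart for $B\times S^2$ in two ways. Firstly, the gluing
parameter at each orbifold node is replaced by its $k$th root, and the isotropy group
acquires a factor $\Z/k$ rotating this root. This does not change the rational cycle.
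Secondly, the automorphisms of the root bundle give a factor $\Z/k$ that acts trivially
on the chart. This divides the cycle by~$k$.

To pass from $D$ to $X$, enlarge the obstruction space by a complement to the image of the normal
operator. Modulo this complement, the normal operator is an isomorphism, so
there are no new solutions near~$u$. Thus, the chart for $X$ has the same base
and the same Kuranishi section, and its obstruction bundle is enlarged by~$\mathcal R$.
This multiplies the virtual class by $c_{\mathrm{top}}(\mathcal R)$.
\end{proof}

\begin{exm}
\label{Hodge}
Let $A=0$ and let the types be $(s,k-s,k-1,1)$. Then $\mathcal R$ is a line bundle, and
its degree on $\MM_{0,4}=\CP^1$ is $-1/k$. To see this, place the marked points at $0,1,\infty,t$.
By Serre duality, the dual line $\mathcal R_t^*$ is spanned by the multivalued form
$$
\eta_t=\zeta^{-s/k}(\zeta-1)^{-(k-s)/k}(\zeta-t)^{-1/k}\,d\zeta.
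$$
As $t\to0$ or $t\to1$, it converges to a non-zero form whose exponent at the node is
greater than $-1$. Extended by zero to the bubble, the limit spans $\mathcal R^*$ at the boundary point.
As $t\to\infty$, the form $t^{1/k}\eta_t$ converges to a non-zero form with a simple pole at the node.
This node has type $0$, and the limit extends over the bubble with the opposite residue to a generator
of $\mathcal R^*$. Hence, $\eta_t^{\otimes k}$ is a section of $(\mathcal R^*)^{\otimes k}$
with one simple zero and no poles.
\end{exm}

Let $\mathcal H$ be the span of all classes $a_j$ with $a\in H^*(B)$ and $0\le j<k$.
For $x,x'\in\mathcal H$, consider the functional
$$
\psi\longmapsto\fib{hx,x',1_1^{\,l},\psi}{A}
$$
on the compactly supported cohomology of the sectors. By~\eqref{hh}, it vanishes on the multiples of~$h$.
So it is the Poincar\'e pairing with $h\cdot(x\star x')_{A,l}$ for a unique class
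$(x\star x')_{A,l}\in\mathcal H$. This class is zero unless $A=0$ or $\omega(A)>0$.

\begin{prop}
\label{Fibre}
Let $A=0$ or $\omega(A)>0$, and let $i,j,l\ge0$.
\begin{itemize}
\item[1)] If $t=i+j+l+\omega(A)<C$, then
$$
(a_i\star b_j)_{A,l}=
\begin{cases}
\bigl((a*b)_A\bigr)_t&\mbox{for } l=0,\\
0&\mbox{for } l>0.
\end{cases}
$$
\item[2)] If $t=l+\omega(A)<C$, then
$$
-k\,(1_s\star1_{k-s})_{A,l}=
\begin{cases}
e_0&\mbox{for } (A,l)=(0,0),\\
1_1&\mbox{for } (A,l)=(0,1),\\
0&\mbox{otherwise.}
\end{cases}
$$
\end{itemize}
\end{prop}

\begin{proof}
In both cases, \eqref{Cong} forces the type of $\psi$ to be $k-t$ if $t>0$ and $0$ if $t=0$.

(1) For $t=0$, we get the cup product on~$X$. For $t>0$, the bundle $\mathcal R$ has rank zero, and
Lemma~\ref{Compare} gives
$$
\fib{ha_i,b_j,1_1^{\,l},c_{k-t}}{A}=\tfrac1k\langle a,b,1,\dots,1,c\rangle_A
$$
with $l$ units on the right. This vanishes for $l>0$ by the fundamental class axiom for~$B$.
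For $l=0$, it is the Poincar\'e pairing of $h((a*b)_A)_t$ with $c_{k-t}$.

(2) For $t=0$, the rank of $\mathcal R$ is zero. The invariant is the orbifold integral of
$h\psi$ over $D$, which equals $\int_X c_1(N)\,h\psi$. The first line now follows from~\eqref{c1N}.

For $t>0$, the rank of $\mathcal R$ is one, and the invariant with $\psi=c_{k-t}$ equals
$$
\frac1k\int_{[\MM_{0,l+3}(B,A)]^{\mathrm{vir}}}c_1(\mathcal R)\;\mathrm{ev}^*c,
$$
where $\mathrm{ev}$ is the evaluation at the last point. It can be non-zero only if $\deg c=d-2$, where
$d$ is the real virtual dimension. Suppose that $A\ne0$. As in the proof of the fundamental class axiom
in~\cite{FuOn}, take the virtual cycle to be the pre-image of a virtual cycle for $\MM_{0,1}(B,A)$
under the map forgetting all points but the last. The latter cycle has dimension $d-2(l+2)<d-2$, so its image in $B$
misses a generic cycle dual to~$c$, and the integral vanishes.
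If $A=0$, the virtual cycle is $\MM_{0,l+3}\times B$ and $d-2=2m+2l-2$. Hence, the integral vanishes
for $l\ge2$. For $l=1$, the invariant is $-k^{-2}\int_Bc$ by Example~\ref{Hodge}, which is the pairing of
$-\frac1kh1_1$ with $c_{k-1}$.
\end{proof}

\subsection{Sections}
An insertion divisible by $h$ confines a marked point to a fibre of $X\to S^2$.
Letting two such fibres collide produces the product~$\star$.

\begin{lem}
\label{Merge}
Let $x,x'\in\mathcal H$ with $x$ of even degree, and let $\Delta$ be a
{\rm(}possibly empty\/{\rm)} list of insertions divisible by~$h$. Then
$$
\sct{hx,hx',\Delta,1_1^{\,l}}{A}=
\sum_{A'}\sum_{n=0}^{l}\binom ln\,\sct{h\,(x\star x')_{A',n},\Delta,1_1^{\,l-n}}{A-A'}.
$$
\end{lem}

\begin{proof}
Apply the WDVV equation to the four classes $hx$, $x'$, $h$, $h$ with further insertions
$\Delta$ and $1_1^{\,l}$. The projection to $S^2$ is holomorphic, so in every non-zero term one factor has a
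section class and the other a fibre class. By~\eqref{hh}, the fibre factor
contains at most one of the given insertions divisible by~$h$.

For the grouping $(hx,x'\mid h,h)$, the fibre factor must be the first one and $\Delta$ must go to the second.
Removing the two copies of $h$ by the divisor axiom, we get the right hand side.

For the grouping $(hx,h\mid x',h)$, the fibre factor must be the second one.
By the divisor axiom, it vanishes unless it has class zero and only three points. The remaining term is
$\sct{hx,h,hx',\Delta,1_1^{\,l}}{A}$, which equals the left hand side.
\end{proof}

The next proposition is the reason for taking $k$ large compared with~$C$.
A section of bounded area that is not contained in $D$ meets $D$ too weakly to
carry a point of type close to $k/2$.

\begin{prop}
\label{Key}
If $j,l\ge0$ and $j+l=-\omega(A)<C$, then
$$
\sct{h1_s,\,h1_{k-s},\,ha_j,\,1_1^{\,l}}{A}=
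\begin{cases}
\frac1k\int_Ba&\mbox{if } A=0,\\
0&\mbox{otherwise.}
\end{cases}
$$
\end{prop}

\begin{proof}
Represent the three factors $h$ by forms with disjoint supports. Consider a twisted
stable map whose first three marked points lie over distinct points $z_1,z_2,z_3\in S^2$.
It has one {\it main\/} component of degree one over $S^2$. The other components form trees
in distinct fibres. Let $A_0\in H_2(B;\Z)$ be the projection of the class of the main component
and $\tau\ge0$ the total area of the other components. The main component has positive area
$\omega(A_0)+C$, so
\begin{equation}
\label{Small}
j+l+\tau=-\omega(A_0)<C.
\end{equation}

Let $p$ be the point of the main component over~$z_1$. It is either the first marked point or
a node leading to a tree that contains the first marked point but not the second.
Applying~\eqref{Cong} to this tree, we see that the type of $p$ is congruent to $s+n$, where $n$ is the sum of the area
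of the tree and the types of its other marked points. (If there is no tree, $n=0$.) By~\eqref{Small},
$0\le n<C$. Then~\eqref{Mid} shows that the type of $p$ is $s+n$ and is at least~$C$.

Suppose that the main component is not contained in~$D$. Its local intersection number with $D$ at $p$
is then at least $C/k$, and all other local intersection numbers are positive.
But the total intersection number is $-\omega(A_0)/k<C/k$ by~\eqref{c1N} and~\eqref{Small},
a contradiction.

So the main component lies in $D$, and it projects to a $J_B$-holomorphic sphere in~$B$.
Hence, $\omega(A_0)\ge0$, and~\eqref{Small} gives $j=l=\tau=\omega(A_0)=0$.
Every component has constant projection to $B$, so $A=0$. By locality, the invariant vanishes for all other~$A$.

Let $A=0$. Since the three marked points lie in different fibres, stability rules out constant components.
The map is a section $\{b\}\times S^2\subset D$, determined by $b\in B$ and $z_1,z_2,z_3$,
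and its automorphism group is~$\Z/k$. The pull-back of $TX$ is the sum of the trivial bundle $T_bB$, the bundle $TS^2$,
and~$u^*N$. The last summand has degree zero and exponents $s/k$ and $(k-s)/k$, so its sheaf
of sections is $\OO(-1)$. None of the summands has $H^1$, and therefore the map is regular.
By locality, the invariant equals $\frac1k\int_Ba$.
\end{proof}

\section{Quantum inverses and orderability}

\subsection{The inverse of the symplectic class}
\label{Inv}
Let $y$ be a formal variable. Define the {\it weight\/} of a monomial $q^Ay^l$, $l\ge0$, to be $\omega(A)+l$.
Let $\mathcal A$ be the set of series in these monomials with coefficients in $H^*(B)$
that have only finitely many terms of weight below any given bound. The quantum product makes $\mathcal A$
into a ring, which is complete with respect to the weight.

\begin{thm}
\label{Inverse}
If a prequantisation bundle over $(B,\omega)$ is not orderable, then there is a finite sum
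$S\in\mathcal A$ such that all terms of $(e+y)*S-1$ have positive weight. In particular, $e+y$ is invertible in~$\mathcal A$.
\end{thm}

\begin{proof}
For $0\le l\le-\omega(A)<C$, put $j=-\omega(A)-l$ and define an even class $S_{A,l}\in H^*(B)$ by
$$
\int_BS_{A,l}\,a=-\frac1{l!}\,\sct{ha_j,1_1^{\,l}}{A}\quad\mbox{for all } a\in H^*(B).
$$
This makes sense even for $j=l=0$, when no insertion has compact support, because the
moduli spaces of sections are compact. For all other pairs $(A,l)$, put $S_{A,l}=0$.
The sections counted here have area at most $C$, so the sum
$$
S=\sum S_{A,l}\,q^Ay^l
$$
is finite by Proposition~\ref{Compact} and Gromov compactness.

Fix a monomial $q^Ay^l$ of non-positive weight. Its coefficient in $(e+y)*S$ is
$$
U_{A,l}=\sum_{A'}(e*S_{A-A',l})_{A'}+S_{A,l-1}.
$$
We have to show that $U_{0,0}=1$ and that all other $U_{A,l}$ vanish.
If $\omega(A)\le-C$, every summand is zero. Otherwise, put $j=-\omega(A)-l\ge0$ and consider the number
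$$
I=k\,\sct{h1_s,\,h1_{k-s},\,ha_j,\,1_1^{\,l}}{A}.
$$
We compute it by applying Lemma~\ref{Merge} twice. By~\eqref{Empty}, only the fibre classes $A'$ with
$$
j+l+\omega(A')=-\omega(A-A')<C
$$
can contribute, so all products that occur are covered by Proposition~\ref{Fibre}.
Merging the first two insertions and using part~(2) of that proposition, we get
$$
I=-\sct{he_0,ha_j,1_1^{\,l}}{A}-l\,\sct{h1_1,ha_j,1_1^{\,l-1}}{A}.
$$
Merging again and using part~(1), we get
\begin{align*}
I&=-\sum_{A'}\sct{h\bigl((e*a)_{A'}\bigr)_{j+\omega(A')},1_1^{\,l}}{A-A'}-l\,\sct{ha_{j+1},1_1^{\,l-1}}{A}\\
&=l!\sum_{A'}\int_BS_{A-A',l}\,(e*a)_{A'}+l!\int_BS_{A,l-1}\,a\\
&=l!\int_BU_{A,l}\,a.
\end{align*}
The last equality uses the symmetry of the three-point invariants of~$B$.
On the other hand, Proposition~\ref{Key} says that $I=\int_Ba$ if $A=0$ (in which case $l=0$) and $I=0$ otherwise.
Since $a$ is arbitrary, the first assertion follows.

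An element of $\mathcal A$ that differs from $1$ by terms of positive weight is inverted by the geometric
series. Hence, the central element $e+y$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem\/~{\rm\ref{main}}]
Write the inverse of $e+y$ in $\mathcal A$ as $\sum_{l\ge0}V_l\,y^l$ with $V_l\in QH(B)$.
Comparing the coefficients of the powers of $y$, we find that $e*V_0=1$ and $e*V_l=-V_{l-1}$.
So $e$ is invertible and $V_l=(-1)^le^{-l-1}$. The inverse has only finitely many terms
of weight below any bound, and therefore $\val(V_l)+l\to+\infty$. This is~\eqref{growth}.
\end{proof}

\subsection{Polarised surfaces}
\label{Scrolls}
The non-orderable examples come from the theorem of Hedicke and Shelukhin
\cite[Theorem~1.5]{HeSh} that the contact boundary of a subcritical Weinstein domain of
dimension at least six is not orderable. We denote by $\PP(E)$ the bundle of one-dimensional
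quotients of a vector bundle~$E$. A scroll over a curve $\Sigma$ has the form $(\PP(E),\OO(1))$
for an ample bundle $E\to\Sigma$ of rank two, and $L^2=\deg E$.

\begin{lem}
\label{Subcrit}
If $(B,L)$ is a scroll with $L^2\ge2$ different from the quadric, then $P(B,L)$ bounds
a subcritical Stein domain.
\end{lem}

\begin{proof}
Any two bundles on $\Sigma$ of the same rank and degree belong to an irreducible family,
and ampleness is a Zariski open condition. By Gray's theorem, we may therefore assume that
$E=M_1\oplus M_2$, where $\deg M_1=L^2-1$ and $\deg M_2=1$. Since the quadric is excluded,
$H^1(\Sigma,M_1^*)\ne0$, and there is a non-split extension
$$
0\longrightarrow\OO\longrightarrow E_1\longrightarrow M_1\longrightarrow0.
$$
A quotient line bundle of $E_1$ is either $M_1$ or receives a non-zero map from~$\OO$.
This map is not an isomorphism because the extension does not split. So all quotients of $E_1$ have positive
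degree. Hence, $E_1$ is ample~\cite{Ha} and has a Griffiths positive Hermitian metric~\cite{Um}.
Choose a metric of positive curvature on $M_2$ as well. The induced metric on $\OO(1)\to\PP(E_1\oplus M_2)$
has positive curvature.

The inclusion $\OO\subset E_1$ defines a section $\sigma$ of $\OO(1)$ with smooth zero divisor $B=\PP(E)$,
and the normal bundle of this divisor is~$L$. The function $-\log|\sigma|^2$ on the complement of $B$ is exhausting and strictly
plurisubharmonic. Its high level sets are regular and contactomorphic to $P(B,L)$.
The complement consists of the pairs $(\xi_1,\xi_2)\in E_1^*\oplus M_2^*$ with $\xi_1(1)=1$, and
$$
-\log|\sigma|^2=\log\bigl(|\xi_1|^2+|\xi_2|^2\bigr).
$$
Thus, all critical points lie on the complex surface $F=\{\xi_2=0\}$, and the Hessian at them is
positive in the $\xi_2$-directions. After a small compactly supported perturbation of the function $|\xi_1|^2$ on $F$, we get a Morse
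function with the same indices as its restriction to~$F$. These indices are at most two, so the sublevel
sets are subcritical Stein domains of complex dimension three.
\end{proof}

\begin{proof}[Proof of Theorem\/~{\rm\ref{Surfaces}}]
The `if' part follows from Lemma~\ref{Subcrit} and~\cite{HeSh}.

Conversely, suppose that $P(B,L)$ is not orderable. By Corollary~\ref{Projective}, $K_B+L$ is not nef.
The cone theorem gives an extremal ray on which $K_B+L$, and hence also $K_B$, is negative.
Such a ray is spanned by a $(-1)$-curve, by the fibre of a $\CP^1$-bundle structure on~$B$,
or by a line in $B=\CP^2$, see \cite[Theorems~1.24 and~1.28]{KoMo}.
The degree of $-K_B$ on these curves is $1$, $2$, and $3$, respectively, and the degree of $L$ is a smaller
positive integer. So the first case is impossible, and in the second case $(B,L)$ is a scroll. It is not the quadric by
Example~\ref{Products}. In the third case, $L=\OO(2)$ because $L^2\ge2$. But then $P(B,L)=\RP^5$,
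which is orderable~\cite{Gi,ElPo}.
\end{proof}

\begin{rem}
For $L^2=1$, the same argument shows that $P(B,L)$ is orderable unless it is the standard
sphere $S^5$ or $(B,L)$ is a scroll. An ample bundle of rank two on $\CP^1$ has degree at least two, so
the base curve of such a scroll has positive genus. These are the only polarised surfaces for which
the question is left open.
\end{rem}

\end{document}
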